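\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Reg}{Reg}
\newcommand{\Sch}{\mathrm{Sch}}

\begin{document}

\title{Schneider's conjecture and exceptional zeros in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a family of abelian varieties with no constant part over a rational base. We prove that the $p$-adic regulator of any set of independent sections is non-zero on almost all ordinary fibres. The rank, the dimension, the number field, the prime $p$ and the $\Z_p$-extension are arbitrary. For elliptic curves we also treat split multiplicative reduction, where the regulator is the one in the exceptional zero conjecture. The proof finds a direction along which the derivative of the $p$-adic height matrix is the geometric N\'eron--Tate matrix. As an application, for every $p$ in an explicit set of primes of density one, infinitely many elliptic curves over $\Q$ of rank exactly two satisfy Schneider's conjecture at $p$.
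\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Schneider \cite{Sch} attached a canonical $p$-adic height pairing to an abelian variety with ordinary reduction above $p$, and conjectured that the cyclotomic pairing is non-degenerate. This is needed in order that the $p$-adic Birch and Swinnerton-Dyer formula of Mazur, Tate and Teitelbaum \cite{MTT} describe a non-zero leading term. Little is known. Bertrand \cite{Ber} proved the conjecture for CM elliptic curves of rank one over $\Q$, and Burungale--Disegni \cite{BD} obtained non-vanishing in anticyclotomic families of CM abelian varieties. For elliptic curves of rank at least two the evidence is numerical, even in the CM case; see the recent discussion in \cite{Ban}.

One may ask instead whether the regulator is non-zero \emph{generically} in an algebraic family. This problem was studied by Wuthrich \cite{Wut}. He showed that the height of a section of an elliptic surface varies $p$-adically continuously, so that non-degeneracy can be tested on many fibres at once. The test is a computation, which has to be carried out for each family and each prime. We prove that generic non-degeneracy holds for every family without constant part over a rational base, at every prime.

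The argument is a $p$-adic counterpart of the decomposition of the real canonical height of a section due to Tate \cite{Ta} and Call \cite{Ca}. Write the parameter in homogeneous coordinates. Up to a set of parameters of small density, the height matrix is then a continuous function of their images in finitely many completions. Rescaling the coordinates at a single place above $p$ does not change the local abelian variety. It does change the height matrix, by a multiple of the geometric height matrix, and the latter is definite. Along these orbits the regulator is therefore a polynomial with non-zero leading coefficient.

\medskip

{\bf Setting and notations.}
Let $K$ be a number field with ring of integers $\cO$, let $p$ be a prime, and let
\[ \rho=(\rho_v)_v:\A_K^\times/K^\times\longrightarrow \Q_p \]
be a non-zero continuous homomorphism. The set $T$ of finite places with $\rho_v(\cO_v^\times)\neq0$ is non-empty and consists of places above $p$.

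Fix positive integers $w_1,\dots,w_n$, and let $\Gm$ act on the affine space $\A^n$ by $c\cdot x=(c^{w_i}x_i)_i$. By a \emph{family} we mean the following data:
\begin{itemize}
\item a non-empty $\Gm$-stable open subset $U\subset\A^n_K$;
\item an abelian scheme $A\to U$ with a polarisation $\phi:A\to A'$, and a lift of the action of $\Gm$ to $(A,\phi)$;
\item equivariant sections $P_1,\dots,P_r\in A(U)$.
\end{itemize}
Taking all $w_i=1$, this covers every polarised abelian variety over $K(t_1,\dots,t_{n-1})$ with $r$ rational points, where $t_i=x_i/x_n$. Other weights arise from Weierstrass equations with weighted homogeneous coefficients.

We denote by $D\in\Q$ the geometric regulator of the sections, defined in Section \ref{ss:geom}. It is non-zero whenever the $P_i$ are independent and $A$ has \emph{no constant part}, that is, no non-zero isogeny factor of its geometric generic fibre is defined over $\bar K$ (Lemma \ref{lem:D}).

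A \emph{parameter} is an element $x\in\cO^n\cap U(K)$. Densities of sets of parameters are computed in boxes, as in Section \ref{ss:dens}.

\medskip

{\bf (i) Regulators at ordinary primes.}
Call a parameter $x$ \emph{ordinary} if $A_x$ has good ordinary reduction at every $v\in T$. The canonical pairing $\langle\,,\rangle_\rho$ on $A_x(K)\times A'_x(K)$ is then defined, and we put
\[ \Reg(x)=\det\big(\langle P_i(x),\phi P_j(x)\rangle_\rho\big)_{i,j}. \]
Fix $v_0\in T$ and write $\rho_{v_0}(\cO_{v_0}^\times)=p^\nu\Z_p$.

\begin{theorem}\label{thm:A}
Assume that $r\geq1$ and $D\neq0$. The ordinary parameters have a density $\mu$. For every integer $k\geq1$, those satisfying
\[ \ord_p\Reg(x)>\ord_pD+r(\nu+k-1) \]
have upper density at most $rp^{-k}\mu$. In particular, the ordinary parameters with $\Reg(x)=0$ have density zero.
\end{theorem}

For example, take $K=\Q$, the cyclotomic height, and an odd prime $p$ at which $D$ is a unit. Then $\ord_p\Reg(x)\leq r$ for a proportion at least $1-r/p$ of the ordinary fibres.

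\medskip

{\bf (ii) Regulators in the presence of exceptional zeros.}
Now let $A=E$ be an elliptic curve. Call $x$ \emph{semistable ordinary} if $E_x$ has good ordinary or multiplicative reduction at every $v\in T$. Put
\[ \mathcal L(x)=\prod_v\frac{\rho_v(q_v)}{\ord_v(q_v)}, \]
where $v$ runs over the split multiplicative places in $T$ and $q_v$ is the Tate period. When $\mathcal L(x)\neq0$, Schneider's norm-adapted height is defined and gives a regulator $\Reg^{\Sch}(x)$. The $p$-adic factor in the exceptional zero conjecture of \cite{MTT} is the product of the $\mathcal L$-invariant and the norm-adapted regulator of the Mordell--Weil group.

\begin{theorem}\label{thm:B}
Assume that $j(E)$ is non-constant and that the $P_i$ are independent. Outside a set of density zero, every semistable ordinary parameter satisfies
\[ \mathcal L(x)\neq0\quad\text{and}\quad\Reg^{\Sch}(x)\neq0. \]
\end{theorem}

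The first inequality is elementary. For $K=\Q$ it holds without exceptions, by \cite{BDGP}.

\medskip

{\bf (iii) Curves of rank two.}
The two theorems above concern the subgroup generated by the sections. They do not decide Schneider's conjecture for a prescribed fibre, and they do not give the full conjecture for fibres of rank greater than $r$. They do give it when the rank is known to be $r$. Combining the method with a descent of Zywina \cite{Zyw} and a theorem of Tao and Ziegler \cite{TZ}, we obtain the following.

Let $\mathcal P$ be the set of primes $p\geq5$ at which $y^2=x(x-1)(x-4)$ has ordinary reduction. This curve has $j=35152/9$, so it has no complex multiplication, and $\mathcal P$ has density one by \cite{Ser}.

\begin{theorem}\label{thm:C}
Let $\Sigma$ be a finite subset of $\mathcal P$. There are infinitely many elliptic curves $E/\Q$, with distinct $j$-invariants, such that $E(\Q)$ has rank exactly two and, for every $p\in\Sigma$, the curve $E$ has good ordinary reduction at $p$ and the cyclotomic $p$-adic height pairing on $E(\Q)\otimes\Q_p$ is non-degenerate.
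\end{theorem}

\section{Preliminaries}

We recall the description of heights by biextensions, following Mazur and Tate \cite{MT}. We then fix our conventions on geometric heights and densities.

\subsection{Unramified splittings}

Let $A$ be an abelian variety over a field $F$, and let $B$ be the Poincar\'e biextension of $(A,A')$ by $\Gm$. Let $\chi$ be a homomorphism from $F^\times$ to a $\Q$-vector space. A \emph{$\chi$-splitting} is a function $\psi$ on $B(F)$ which is additive for both partial group laws and satisfies $\psi(cb)=\chi(c)+\psi(b)$.

If $b$ lies above $(P,Q)$, let $[m]b$ be the point above $(mP,mQ)$ obtained by multiplying by $m$ for both laws. Then $\psi([m]b)=m^2\psi(b)$.

Suppose that $F$ is the fraction field of a discrete valuation ring $R$. We use two facts from \cite[Expos\'e VIII, Th\'eor\`eme 7.1]{SGA7}. First, restriction to the generic fibre is fully faithful on biextensions by $\Gm$ of smooth commutative $R$-group schemes of finite type. Second, $B$ extends to a biextension $\mathcal B$ of the identity components of the N\'eron models. Since the component groups are finite, there is a unique $\ord$-splitting
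\[ \lambda=\lambda_R:B(F)\longrightarrow\Q \]
which vanishes on $\mathcal B(R)$. Its values have bounded denominators.

\begin{lemma}\label{lem:model}
Let $\mathcal G,\mathcal G'$ be smooth separated $R$-group schemes with connected fibres and with generic fibres $A,A'$. Let $\mathcal C$ be a biextension of $(\mathcal G,\mathcal G')$ extending $B$. Then $\lambda$ vanishes on $\mathcal C(R)$.

Consequently, $\lambda$ is unchanged by an extension of discrete valuation rings with the same uniformiser.
\end{lemma}

\begin{proof}
By the N\'eron property, $\mathcal G$ and $\mathcal G'$ map to the identity components of the N\'eron models. The pull-back of $\mathcal B$ has the same generic fibre as $\mathcal C$, so it is $\mathcal C$ by full faithfulness. Thus $\mathcal C(R)\subset\mathcal B(R)$. For the last assertion, apply this to the base change of $\mathcal B$.
\end{proof}

\subsection{Canonical p-adic heights}\label{ss:heights}

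Let $A$ be defined over $K_v$, with $v$ finite. If $v\notin T$, put $\psi_v=\rho_v(\pi_v)\lambda$, where $\pi_v$ is a uniformiser.

Suppose that $v\in T$ and that $A$ has good ordinary reduction, or is an elliptic curve with multiplicative reduction. The formal groups $\hat A,\hat A'$ are then of multiplicative type. The formal completion of $\mathcal B$ at its identity has a unique trivialisation $\sigma:\hat{\mathcal B}\to\hat{\mathbb G}_m$. The canonical splitting $\psi_v$ is the $\rho_v$-splitting which extends $\rho_v\circ\sigma$; see \cite[\S1]{MT}.

For a Tate curve of period $q$, the trivialisation $\sigma$ is expressed in terms of the Tate parameters $u,u'$ of the two points by the quotient
\begin{equation}\label{eq:theta}
\frac{\theta(uu')}{\theta(u)\theta(u')},\qquad \theta(u)=(1-u)\prod_{m\geq1}(1-q^mu)(1-q^mu^{-1})(1-q^m)^{-2}.
\end{equation}
If $\rho_v(q)\neq0$, the norm-adapted splitting is given above the formal groups by
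\begin{equation}\label{eq:sch}
\psi_v^{\Sch}=\psi_v\pm\frac{\rho_v(u)\rho_v(u')}{\rho_v(q)}.
\end{equation}
See \cite[Chapter II]{MTT} and \cite{Wer}. The sign depends only on conventions and plays no role here.

All these splittings are invariant under isomorphisms of abelian varieties. For $A$ over $K$ and any $b\in B(K)$ above $(P,Q)$, the height pairing is
\[ \langle P,Q\rangle_\rho=\sum_v\psi_v(b). \]
The norm-adapted height is obtained by using \eqref{eq:sch} at the split multiplicative places of $T$.

\subsection{The geometric regulator}\label{ss:geom}

Return to a family $A\to U$. Let $f=(f_1,\dots,f_n)$ be a tuple of binary forms of degrees $w_1,\dots,w_n$ whose coefficients are independent indeterminates. Let $L$ be an algebraic closure of the field they generate over $K$, and put
\[ \xi=f(t,1)\in U(L(t)). \]
Thus $A_\xi$ is the restriction of the family to a generic weighted line.

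For a point $b$ of the Poincar\'e biextension over $L(t)$ above $(P,\phi Q)$, the sum
\begin{equation}\label{eq:geom}
\sum_{y\in\mathbb P^1(L)}\lambda_y(b)
\end{equation}
is, up to a universal sign, the N\'eron--Tate pairing of $P$ and $Q$; see \cite{MT}. This pairing takes rational values. By the Lang--N\'eron theorem, it is positive definite modulo torsion and the $L(t)/L$-trace; see \cite{Con}. We define $D$ to be its determinant on $P_1(\xi),\dots,P_r(\xi)$.

\begin{lemma}\label{lem:D}
If the $P_i$ are independent and $A$ has no constant part, then $D\neq0$.
\end{lemma}

\begin{proof}
The point $\xi$ lies over the generic point of $U$, so the $P_i(\xi)$ are independent. It remains to see that the trace is zero.

Otherwise, some simple abelian variety $C/L$ admits a non-zero map to $A_\xi$. Specialising at $t=0$ and $t=1$, we find that $C$ is an isogeny factor of both $A_{f(0,1)}$ and $A_{f(1,1)}$. Hence $C$ can be defined over the algebraic closure of each of the fields $K(f(0,1))$ and $K(f(1,1))$. These fields are algebraically independent over $K$. So $C$ can be defined over $\bar K$, contrary to the hypothesis.
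\end{proof}

\begin{remark}
Theorem \ref{thm:A} assumes only that $D\neq0$. It therefore also applies to families of twists of a fixed elliptic curve, with or without complex multiplication, provided that $A_\xi$ is not a constant curve over $L(t)$ and the sections are independent.
\end{remark}

\subsection{Densities}\label{ss:dens}

Identify $\cO^n$ with $\Z^N$ by means of a basis of $\cO$. Densities and upper densities are taken in the boxes $\prod_i[-H_i,H_i]$ as $\min H_i\to\infty$.

Let $S$ be a finite set of finite places. By the Chinese remainder theorem, a subset of $\prod_{v\in S}\cO_v^n$ whose boundary has Haar measure zero defines a subset of $\cO^n$ whose density is its measure.

We also use Ekedahl's sieve, in the form of \cite[Lemma 5.1]{Poo}. It states that if $F_1,F_2\in\Z[y_1,\dots,y_N]$ are coprime over $\Q$, then the upper density of the $y$ for which $F_1(y)$ and $F_2(y)$ have a common prime factor greater than $Y$ tends to zero as $Y\to\infty$.

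\begin{lemma}\label{lem:sieve}
Let $g_1,\dots,g_s\in\cO[x_1,\dots,x_n]$ define a subvariety of $\A^n_K$ of codimension at least two. For every $\epsilon>0$ and every sufficiently large $S$, the set of $x\in\cO^n$ for which some finite place $v\notin S$ divides all the $g_l(x)$ has upper density less than $\epsilon$.
\end{lemma}

\begin{proof}
The ideal generated by the $g_l$ contains two polynomials which are coprime over $K$. Their norms, viewed as polynomials on $\Z^N$, are again coprime, because over $\bar\Q$ the conjugates under different embeddings of $K$ involve disjoint sets of linear coordinates. Apply the sieve to these norms.
\end{proof}

\section{The derivative of the height matrix}

\subsection{Homogeneous trivialisations}

From now on, $B$ denotes the Poincar\'e biextension of the family $A\to U$. The action of $\Gm$ gives isomorphisms $c_*:B_x\to B_{c\cdot x}$. The following construction does not depend on $p$ or $\rho$.

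\begin{propo}\label{prop:e}
There are an integer $M\geq1$, morphisms $e_{ij}:U\to B$ above $(MP_i,M\phi P_j)$, integers $d_{ij}$, and weighted homogeneous polynomials $g_1,\dots,g_s\in\cO[x_1,\dots,x_n]$ with the following properties.
\begin{enumerate}
\item[(a)] We have $e_{ij}(c\cdot x)=c^{d_{ij}}\,c_*e_{ij}(x)$.
\item[(b)] The common zero locus $Z\subset\A^n_K$ of the $g_l$ has codimension at least two.
\item[(c)] Let $R\supset\cO$ be a discrete valuation ring with fraction field $F$, and let $x\in R^n\cap U(F)$. If some $g_l(x)$ is a unit of $R$, then $\lambda_R(e_{ij}(x))=0$.
\end{enumerate}
\end{propo}

\begin{proof}
Only finitely many prime divisors $\Delta$ of $\A^n_K$ are disjoint from $U$. Choose $M$ to annihilate the component groups of $A$ and $A'$ at their generic points.

Take a point $b$ of $B$ over $K(U)$ above $(MP_i,M\phi P_j)$. As $\Delta$ runs over all prime divisors of $\A^n_K$, the numbers $\lambda_\Delta(b)$ are integers, and almost all are zero. The divisor $\sum\lambda_\Delta(b)\Delta$ is principal. Dividing $b$ by a function with this divisor gives a point $e_{ij}$ such that $\lambda_\Delta(e_{ij})=0$ for every $\Delta$. As a rational section of a $\Gm$-torsor over $U$, it has neither zeros nor poles, so it is a morphism on $U$.

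The quotient of $e_{ij}(c\cdot x)$ by $c_*e_{ij}(x)$ is a unit on $\Gm\times U$. It therefore has the form $c^{d_{ij}}\eta(x)$. Setting $c=1$ gives $\eta=1$, which proves (a).

Let $\Delta$ be disjoint from $U$. Over the local ring at its generic point we have the identity components of the N\'eron models, their biextension, and the integral points $e_{ij}$ of that biextension. These data spread out to an open neighbourhood $\mathcal V_\Delta$ of that point in $\A^n_\cO$. After shrinking, the group schemes are smooth and separated with connected fibres, and the data agree with $A,A',B,e_{ij}$ over $\mathcal V_\Delta\cap U$. In the same way, $A,A',B,e_{ij}$ spread out to an open subset $\mathcal V_0\subset\A^n_\cO$ with generic fibre $U$.

Let $\mathcal V$ be the union of these open sets. Choose equations $h_1,\dots,h_a$ for its complement, and let the $g_l$ be all their weighted homogeneous components. Since $\mathcal V$ contains every point of codimension at most one of $\A^n_K$, property (b) holds.

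Finally, let $x$ be as in (c), and let $\mathfrak m$ be the maximal ideal of $R$. For an indeterminate $c$, one of the polynomials $h_\alpha(c\cdot x)\in R[c]$ is non-zero modulo $\mathfrak m$. The ring $R'=R[c]_{\mathfrak mR[c]}$ is a discrete valuation ring with the same uniformiser as $R$, and both $c$ and $h_\alpha(c\cdot x)$ are units in it. So the $R'$-point $c\cdot x$ lies in $\mathcal V_0$ or in some $\mathcal V_\Delta$. By Lemma \ref{lem:model} and (a),
\[ 0=\lambda_{R'}(e_{ij}(c\cdot x))=d_{ij}\ord(c)+\lambda_{R'}(e_{ij}(x))=\lambda_R(e_{ij}(x)).\qedhere \]
\end{proof}

Put $G=M^{-2}(d_{ij})_{i,j}$.

\begin{propo}\label{prop:G}
We have $\det G=\pm D$.
\end{propo}

\begin{proof}
We first check that the generic weighted line avoids $Z$. Evaluation at a point $(a,b)\neq(0,0)$ is a surjective linear map from the space of tuples of forms to $\A^n$. Since $Z$ is $\Gm$-stable, the condition that the value lie in $Z$ depends only on $(a:b)$. It defines a closed set of codimension at least two in the product of the space of tuples with $\mathbb P^1$. This set cannot dominate the space of tuples. Hence $f(a,b)\notin Z$ for all $(a:b)\in\mathbb P^1(L)$.

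Proposition \ref{prop:e}(c) now gives $\lambda_y(e_{ij}(\xi))=0$ for every $y\neq\infty$. It also gives $\lambda_\infty(e_{ij}(f(1,t^{-1})))=0$. Since $\xi=t\cdot f(1,t^{-1})$, part (a) yields
\[ \lambda_\infty(e_{ij}(\xi))=d_{ij}\ord_\infty(t)=-d_{ij}. \]
Thus the sum \eqref{eq:geom} for the pair $(MP_i,M\phi P_j)$ equals $-d_{ij}$.
\end{proof}

\subsection{A semi-local formula}

For each $v\in T$, let $X_v\subset U(K_v)$ be a $K_v^\times$-stable set on whose fibres we have chosen one of the splittings of Section \ref{ss:heights}, invariantly under isomorphisms. Denote that splitting by $\psi_v$. For $v\notin T$ put $X_v=U(K_v)$.

For a finite set $S\supset T$ of finite places and $z=(z_v)\in\prod_{v\in S}X_v$, define
\[ H_S(z)=M^{-2}\Big(\sum_{v\in S}\psi_v(e_{ij}(z_v))\Big)_{i,j}. \]
Call a parameter $x$ \emph{$S$-regular} if no finite place outside $S$ divides all the $g_l(x)$.

\begin{propo}\label{prop:H}
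\begin{enumerate}
\item[(a)] Let $x$ be an $S$-regular parameter lying in $X_v$ for all $v\in T$. Then the matrix of heights of the pairs $(P_i(x),\phi P_j(x))$ is $H_S(x)$.
\item[(b)] Let $v\in S$, and let $c\in K_v^\times$ act on the $v$-component of $z$ alone. Then
\[ H_S(c\cdot z)=H_S(z)+\rho_v(c)\,G. \]
In particular, if $D\neq0$, then $\det H_S(c\cdot z)$ is a polynomial of degree $r$ in $\rho_v(c)$, with leading coefficient $\pm D$.
\end{enumerate}
\end{propo}

\begin{proof}
Compute the height of $(MP_i(x),M\phi P_j(x))$ using the point $e_{ij}(x)$. The terms at places outside $S$ vanish by Proposition \ref{prop:e}(c), which proves (a).

Since $\psi_v\circ c_*=\psi_v$, Proposition \ref{prop:e}(a) gives the formula in (b). The last assertion follows from Proposition \ref{prop:G}.
\end{proof}

\section{Non-vanishing of regulators}

\subsection{Continuity of the local splittings}

We need $H_S$ to be continuous. For elliptic surfaces, results of this kind are due to Wuthrich \cite{Wut}. We give a proof in our setting. Write $1_x$ for the identity of $B_x$ above $(0,0)$.

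\begin{lemma}\label{lem:origin}
Let $X\subset U(K_v)$ be open. Let $\psi$ be a function on the $K_v$-points of $B$ above $X$ which is a $\rho_v$-splitting on each fibre. If $\psi$ is continuous on a neighbourhood of $1_x$ in $B(K_v)$ for every $x\in X$, then $\psi$ is continuous.
\end{lemma}

\begin{proof}
Let $b_0\in B_x(K_v)$, and let $W$ be such an open neighbourhood of $1_x$. The groups $A_x(K_v)$ and $A'_x(K_v)$ are profinite. Hence there are $m\geq1$ and $c\in K_v^\times$ with $c\,[m]b_0\in W$. For $b$ near $b_0$ we still have $c\,[m]b\in W$, and
\[ \psi(b)=m^{-2}\big(\psi(c\,[m]b)-\rho_v(c)\big).\qedhere \]
\end{proof}

\begin{propo}\label{prop:cont}
\begin{enumerate}
\item[(a)] For $v\notin T$, the splitting $\psi_v$ is continuous above $U(K_v)$.
\item[(b)] For $v\in T$, the locus of good ordinary reduction is open and closed in $U(K_v)$, and $\psi_v$ is continuous above it.
\item[(c)] For elliptic curves, the same holds for the loci of split and of non-split multiplicative reduction. Moreover, $\psi_v^{\Sch}$ is continuous above the open subset of the split locus where $\rho_v(q)\neq0$.
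\end{enumerate}
\end{propo}

\begin{proof}
Fix $x_0\in U(K_v)$. By Lemma \ref{lem:origin}, continuity need only be checked near $1_{x_0}$.

(a) Choose analytic coordinates $y$ along the fibres of $A$ near the origin of $A_{x_0}$, vanishing on the zero section. The group law is $y+y'+O(|y||y'|)$, uniformly for $x$ near $x_0$. Thus the balls of a fixed small radius are open subgroups $A_x^\circ\subset A_x(K_v)$. Define $A_x'^\circ$ in the same way.

Let $s$ be a continuous local section of $B\to A\times_UA'$ through $1_{x_0}$. The element
\[ s(P+P',Q)/\big(s(P,Q)\,s(P',Q)\big)\in K_v^\times \]
varies continuously, and equals $1$ at the origin above $x_0$. After shrinking the neighbourhoods, it is always a unit. So for $Q\in A_x'^\circ$, the function $P\mapsto\lambda(s(P,Q))$ is a homomorphism from $A_x^\circ$ to a cyclic subgroup of $\Q$.

Such a homomorphism is zero, because $A_x^\circ$ has a subgroup of finite index which is a $\Z_\ell$-module, where $\ell$ is the residue characteristic. Therefore $\lambda(c\,s(P,Q))=\ord_v(c)$, and $\lambda$ is locally constant near $1_{x_0}$.

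(b) Choose a large integer $l$ prime to $p$. Let $\mathcal M/\Z[1/l]$ be the fine moduli scheme of polarised abelian varieties of the given dimension and degree with level $l$ structure \cite[Theorem 7.9]{GIT}. Put $F=K_v(A_{x_0}[l])$. For $x$ near $x_0$ we have $K_v(A_x[l])=F$ by Krasner's lemma. A level structure at $x_0$ extends to a continuous classifying map $x\mapsto\kappa(x)\in\mathcal M(F)$.

The variety $A_x$ has good ordinary reduction exactly when $F/K_v$ is unramified and $\kappa(x)$ is an integral point with ordinary reduction. Such integral points form a compact open subset of the Hausdorff space $\mathcal M(F)$. This proves the first assertion.

Suppose now that $x_0$ lies in this locus. Points of $B(K_v)$ near $1_{x_0}$ map continuously to $\cO_F$-points of the universal biextension having the same reduction as $1_{x_0}$. Let $b,b'$ be two of them which are congruent modulo $\pi_v^m$. Over $\cO_F/\pi_v^m$ they define the same point of the same formal biextension.

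Two trivialisations of that biextension differ by a bilinear map $\hat A\times\hat A'\to\hat{\mathbb G}_m$. This map is trivial, by the rigidity of homomorphisms between formal groups of multiplicative type. Hence $\sigma(b)\equiv\sigma(b')\pmod{\pi_v^m}$. So $\sigma$ is continuous, and so is $\rho_v\circ\sigma$.

(c) The reduction is multiplicative exactly when $|j|_v>1$ and $F=K_v(\sqrt{-c_4/c_6})$ is unramified over $K_v$. It is split exactly when, in addition, $F=K_v$. These conditions are locally constant in $x$.

The period $q$ is an analytic function of $j$. Locally in $x$, an isomorphism over $F$ with the Tate curve is given by a change of Weierstrass coordinates depending continuously on $x$. In \eqref{eq:theta}, the factor $\theta(u)/(1-u)$ is a unit depending continuously on $(q,u)$ for $|u|_v=1$. Thus $\sigma$ is continuous near $1_{x_0}$. The last assertion follows from \eqref{eq:sch}.
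\end{proof}

\subsection{The density estimate}

\begin{propo}\label{prop:dens}
Assume that $r\geq1$ and $D\neq0$. For each $v\in T$, suppose that $X_v$ is open, that its boundary in $K_v^n$ has measure zero, and that $\psi_v$ is continuous above it.

Then the parameters lying in all the $X_v$ have a density $\mu$. For every $k\geq1$, those whose height determinant has valuation greater than $\ord_pD+r(\nu+k-1)$ have upper density at most $rp^{-k}\mu$.
\end{propo}

\begin{proof}
Let $\epsilon>0$. By Lemma \ref{lem:sieve}, choose $S\supset T$ such that the parameters which are not $S$-regular have upper density less than $\epsilon$. Put
\[ X=\prod_{v\in S}(X_v\cap\cO_v^n). \]
The complement of $U(K_v)$ in $K_v^n$ has measure zero. So $X$ has boundary of measure zero, and its measure $\mu$ does not depend on $S$. This proves the first assertion.

Let
\[ Y=\{z\in X:\ \ord_p\det H_S(z)>\ord_pD+r(\nu+k-1)\}. \]
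The function $H_S$ is continuous, by the hypothesis and Proposition \ref{prop:cont}(a). Hence $Y$ is open and closed in $X$, and its boundary has measure zero.

The group $\cO_{v_0}^\times$ acts on $X$ through the $v_0$-component and preserves its measure. Fix $z\in X$. By Proposition \ref{prop:H}(b), there are $\beta_1,\dots,\beta_r\in\bar\Q_p$ such that
\[ \det H_S(c\cdot z)=\pm Dp^{r\nu}\prod_{i=1}^r\big(p^{-\nu}\rho_{v_0}(c)-\beta_i\big)\qquad(c\in\cO_{v_0}^\times). \]
If $c\cdot z\in Y$, one of the factors in the product has valuation greater than $k-1$. For each $i$, this places $p^{-\nu}\rho_{v_0}(c)$ in at most one class modulo $p^k$.

The homomorphism $p^{-\nu}\rho_{v_0}:\cO_{v_0}^\times\to\Z_p$ is surjective, so it carries Haar probability measure to Haar probability measure. Thus the set of $c$ with $c\cdot z\in Y$ has measure at most $rp^{-k}$. Integrating over $z$ and using Fubini's theorem, we find that $Y$ has measure at most $rp^{-k}\mu$.

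By Proposition \ref{prop:H}(a), the parameters in the statement have upper density at most $rp^{-k}\mu+\epsilon$. Since $\epsilon$ is arbitrary, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $v\in T$, take $X_v$ to be the locus of good ordinary reduction. By Proposition \ref{prop:cont}(b), it is open, its boundary lies in $K_v^n\setminus U(K_v)$, and $\psi_v$ is continuous above it. Proposition \ref{prop:dens} gives the estimate. Letting $k\to\infty$ gives the last assertion.
\end{proof}

\subsection{The exceptional case}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $v\in T$, and let $N_v\subset U(K_v)$ be the set of points with split multiplicative reduction and $\rho_v(q)=0$. It is $K_v^\times$-stable, and it is closed in $U(K_v)$ by Proposition \ref{prop:cont}(c).

Since $\rho_v(\cO_v^\times)$ is infinite, the kernel of $\rho_v$ has measure zero in $K_v^\times$. Since $j$ is non-constant, the map $x\mapsto j(E_x)$ is a submersion outside a proper closed subvariety of $U$. The map $j\mapsto q$ is an analytic isomorphism from $\{|j|_v>1\}$ to the punctured open unit disc. It follows that $N_v$ has measure zero, and so does its closure in $K_v^n$. Therefore the parameters with $\mathcal L(x)=0$ have density zero.

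Now let $X_v$ be the locus of good ordinary or multiplicative reduction, with $N_v$ removed. Use $\psi_v^{\Sch}$ on its split multiplicative part and the canonical splitting elsewhere. By Proposition \ref{prop:cont}, these data satisfy the hypotheses of Proposition \ref{prop:dens}. Lemma \ref{lem:D} gives $D\neq0$. Letting $k\to\infty$ completes the proof.
\end{proof}

\section{Applications to Schneider's conjecture}

\subsection{A family of rank two}

Let $K=\Q$. Give the variables $m,n$ the weights $2,1$, and put
\[ \ell_1=m+16n^2,\qquad \ell_2=m+25n^2. \]
Over the open set $U=\{m\ell_1\ell_2\neq0\}$, consider the elliptic curve
\[ E_{m,n}:\ y^2=x^3-5\ell_1x^2+4\ell_1\ell_2\,x \]
with the sections
\[ P_1=(\ell_1,\,6n\ell_1),\qquad P_2=\big(36n^2,\,12n(m-2n^2)\big). \]
Giving $x,y$ the weights $2,3$ makes this a family in our sense. The family is taken from \cite{Zyw}. We use the following two results.

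\begin{theorem}[Zywina \cite{Zyw}]\label{thm:Z}
Let $m,n$ be positive integers such that $m$, $\ell_1$ and $\ell_2$ are primes congruent to $11$ modulo $24$. Then $E_{m,n}(\Q)$ has rank two.
\end{theorem}

\begin{theorem}[Tao--Ziegler \cite{TZ}]\label{thm:TZ}
Let $\mathcal A$ be a set of primes of positive relative upper density. Let $F_1,\dots,F_a\in\Z[X]$ vanish at $0$. Then there are infinitely many pairs of positive integers $(m,h)$ such that $m+F_i(h)\in\mathcal A$ for all $i$.
\end{theorem}

\begin{lemma}\label{lem:indep}
The family $E_{m,n}$ has non-constant $j$-invariant, and $P_1,P_2$ are independent. Hence $D\neq0$.
\end{lemma}

\begin{proof}
The cubic is nodal at $(m,n)=(0,1)$, so $j$ has a pole and is non-constant.

Work over $F=\Q(m,n)$. The discriminant of the quadratic factor of the cubic is $9m\ell_1$, which is not a square. So $P_0=(0,0)$ is the only point of order two. The descent homomorphism $\alpha:E(F)\to F^\times/F^{\times2}$ given by the $x$-coordinate satisfies
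\[ \alpha(P_0)=\ell_1\ell_2\neq1,\qquad\alpha(P_2)=1. \]
In particular, the $2$-primary torsion subgroup of $E(F)$ is $\{O,P_0\}$.

Suppose that $P_1$ and $P_2$ are dependent. Then $aP_1+bP_2\in\{O,P_0\}$ for some integers $a,b$ which are not both even. At $(m,n)=(1,0)$, the sections $P_1$ and $P_2$ specialise to the distinct points $(1,0)$ and $P_0$ of order two. It follows that $a$ is even, $b$ is odd and $aP_1+bP_2=P_0$. Applying $\alpha$ gives a contradiction.

The last assertion follows from Lemma \ref{lem:D}.
\end{proof}

\subsection{Non-degeneracy on the whole Mordell--Weil group}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Apply Proposition \ref{prop:e} to this family. The set $Z\subset\A^2_\Q$ is finite and $\Gm$-stable, so it is contained in the origin. By the Nullstellensatz, there is a finite set of primes $S\supset\Sigma\cup\{2,3\}$ such that every parameter $(m,n)$ with $\gcd(m,n)=1$ is $S$-regular.

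Define $z\in\prod_{\ell\in S}\Z_\ell^2$ by $z_\ell=(11,0)$ for $\ell=2,3$ and $z_\ell=(1,0)$ otherwise. All these points lie in $U$. The fibre at $(1,0)$ is $y^2=x(x-1)(x-4)$, which has good ordinary reduction at each $p\in\Sigma$.

For $p\in\Sigma$, let $R_p=\det H_S$ be the determinant attached to the $p$-adic cyclotomic character, for which $T=\{p\}$. By Proposition \ref{prop:H}(b) and Lemma \ref{lem:indep}, there is $c_p\in\Z_p^\times$ such that $R_p$ becomes non-zero when $z_p$ is replaced by $c_p\cdot z_p$. By the same proposition, this replacement does not change $R_{p'}$ for $p'\neq p$, since the character defining $R_{p'}$ is unramified at $p$. Make these replacements for all $p\in\Sigma$.

We obtain a point with components in $\Z_\ell^\times\times\{0\}$ at which all the $R_p$ are non-zero. By Proposition \ref{prop:cont}, this remains true in a neighbourhood, and the reduction remains good and ordinary there. So there are a multiple $Q$ of $24$ and an integer $m_0\equiv11\pmod{24}$, prime to $Q$, with the following property. Whenever
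\[ m\equiv m_0,\qquad n\equiv0\pmod Q, \]
the curve $E_{m,n}$ has good ordinary reduction at $p$ and $R_p(m,n)\neq0$, for every $p\in\Sigma$.

Apply Theorem \ref{thm:TZ} to the primes congruent to $m_0$ modulo $Q$ and to the polynomials $0$, $16Q^2X^2$ and $25Q^2X^2$. With $n=Qh$, we obtain infinitely many pairs $(m,n)$ in the above classes for which $m,\ell_1,\ell_2$ are distinct primes congruent to $11$ modulo $24$.

Such a pair is coprime, since otherwise $m$ would divide $\ell_1$. By Proposition \ref{prop:H}(a), the $p$-adic regulator of $P_1,P_2$ on $E_{m,n}$ equals $R_p(m,n)$, which is non-zero. The two points are therefore independent. By Theorem \ref{thm:Z}, they form a basis of $E_{m,n}(\Q)\otimes\Q_p$. Hence the height pairing is non-degenerate.

Finally, distinct coprime pairs of positive integers give distinct values of $m/n^2$, and $j(E_{m,n})$ is a non-constant rational function of $m/n^2$. So infinitely many $j$-invariants occur.
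\end{proof}

Our argument requires all the homogeneous coordinates of the parameter to vary. It leaves the following open.

\begin{question}
Let $E/\Q(t)$ have non-constant $j$-invariant. Is the $p$-adic regulator of a set of independent sections non-zero for all but finitely many ordinary specialisations?
\end{question}

\end{document}
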